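\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\res}{\operatorname{Res}}
\newcommand{\DHs}{\mathrm{DH}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Embedded Minimal Surfaces Cut into Disks by Two Vertical Symmetry Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\sc Abstract.}
Suppose that two orthogonal vertical symmetry planes cut a complete embedded minimal surface of finite total curvature into four disks, and that its middle ends are planar. We show that its genus is bounded in terms of its number of ends. This disproves the conjecture of Weber and Wolf that the surfaces $\DHs_{m,n}$ are embedded for all $n\ge m\ge 1$.

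\section{Introduction}

In this paper, an {\em embedded minimal surface} is always connected, complete, non-flat, and of finite total curvature in $\R^3$. Such a surface is conformally a compact Riemann surface of genus $g$ with $r$ punctures. After a rotation its ends are horizontal and ordered by height. The top and bottom ends are catenoidal, and each middle end is planar or catenoidal (\cite{hk}).

The catenoid is the only example with $r=2$ (\cite{sch}) and the only one with $g=0$ (\cite{lr}). Costa found an example with three ends and genus one (\cite{cos}), and Hoffman and Meeks found examples with three ends and any positive genus (\cite{hm}). The Hoffman--Meeks conjecture predicts that a pair $(g,r)$ with $r\ge3$ occurs exactly when $g\ge r-2$ (see \cite{mp}). Surfaces with four ends appear in the work of Wohlgemuth (\cite{woh}). Those of Kapouleas (\cite{kap}) and Traizet (\cite{tr}) have many ends and much larger genus.

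The standard candidates for the existence half of the conjecture are the surfaces $\DHs_{m,n}$ of Weber and Wolf (\cite{ww}), where $n\ge m\ge1$. They have genus $m+n+1$, two catenoidal ends and $2m+1$ planar ends, and two orthogonal vertical symmetry planes cut them into four disks. Weber and Wolf conjectured that all of them are embedded (\cite[\S1.1]{ww}). This would realize every pair $(g,r)$ with $r\ge5$ odd and $g\ge r-2$.

We will show that this conjecture is false for every $m$. Among the embedded minimal surfaces with $r$ ends whose middle ends are planar and which are cut into disks in this way, only finitely many genera occur (Theorem \ref{thm:embedded}).

The obstruction already appears in the period problem. For the Weierstrass data \eqref{eq:dh} below, which are those of $\DHs_{m,n}$ as we read \cite{ww}, the periods cannot be closed when $n$ is large compared to $m$. This is incompatible with the existence statement of \cite[Theorem B(i)]{ww} for such $n$. Our proof uses nothing from \cite{ww}, and we return to this point in Remark \ref{rem:ww}.

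We follow the approach of Fujimori and Weber (\cite{fw}) to triply periodic surfaces. They parametrize the piece between the vertical symmetry planes by a strip, so that the height differential is $dz$ and the Gauss map is a Schwarz--Christoffel integrand with prevertices on the two edges. We do the same with finitely many prevertices. What we add is an identity that expresses the size of each handle as an integral with positive integrand. It prevents the handles from becoming small, so that there is room for only boundedly many.

This identity is in the spirit of Rice's $J$-integral (\cite{rice}) and of the Pohozaev identity of Ros-Oton and Serra (\cite{rs}), in which the coefficient of a square root singularity also appears squared. The closest earlier nonexistence results we know are Weber's for the Horgan surface (\cite{web}) and \cite[Theorem B(ii)]{ww}, which excludes too {\em few} handles. Infinite chains of handles along a line were studied by Meeks and Wolf (\cite{mw}) and by Bi (\cite{bi}).

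\section{An identity for corners}

This section contains the analytic tool of the paper. It concerns pairs of non-negative harmonic functions on the upper half plane $\Hh$.

Let $X_1,X_2\ge0$ be harmonic on $\Hh$, and write $X_j=\im f_j$ with $f_j$ holomorphic. By the Herglotz representation (\cite{don}),
\begin{equation}\label{eq:herglotz}
f_j'(w)=c_j+\frac1\pi\int_\R\frac{d\mu_j(t)}{(t-w)^2}
\end{equation}
with a constant $c_j\ge0$ and a positive measure $\mu_j$. On every open interval to which $X_j$ extends continuously we have $d\mu_j=X_j(t)\,dt$. All square roots below are principal branches.

\begin{definition}\label{df:corner}
The pair $(X_1,X_2)$ has a {\em corner of strength} $\kappa>0$ at $p\in\R$ if both functions tend to $0$ at $p$ and, possibly after exchanging the indices,
\[
f_1'=(w-p)^{-1/2}A_1(w),\qquad f_2'=i\,(w-p)^{-1/2}A_2(w)
\]
near $p$. Here $A_1,A_2$ are holomorphic near $p$, real on the real axis, and $A_1(p)=A_2(p)=\kappa/2$.
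\end{definition}

Thus on the real axis near $p$, $X_1$ vanishes to the right of $p$ and $X_2$ vanishes to the left. On the other side each of them is asymptotic to $\kappa\sqrt{|t-p|}$.

\begin{proposition}\label{prop:identity}
Let $(X_1,X_2)$ have a corner of strength $\kappa$ at $p$, and let $q>p$ be a point near which both functions are continuous up to the boundary. Suppose that $f_1'^2+f_2'^2$ extends holomorphically across $[p,q]$ and is real there. Then
\begin{equation}\label{eq:identity}
\kappa^2(q-p)^2=\frac{16}{\pi}\sum_{j=1}^2\int_{(p,q)}(q-t)
\left(c_j+\frac1\pi\int_{\R\setminus(p,q)}\frac{s-q}{(s-t)^3}\,d\mu_j(s)\right)d\mu_j(t).
\end{equation}
All integrands on the right are non-negative.
\end{proposition}

\begin{proof}
The last claim holds because $s-q$ and $s-t$ are both negative for $s\le p$ and both non-negative for $s\ge q$.

Split $f_j'=u_j+v_j$, where
\[
u_j(w)=\frac1\pi\int_{(p,q)}\frac{d\mu_j(t)}{(t-w)^2}.
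\]
Then $u_j$ is holomorphic off $[p,q]$, real on $\R\setminus[p,q]$, and $O(w^{-2})$ at infinity. By \eqref{eq:herglotz}, $v_j$ is holomorphic on the two open half planes and across $(p,q)$, where it is real.

Just to the right of $p$ the measure $\mu_1$ vanishes, and just to the left $\mu_2$ does. Hence $u_1$ and $v_2$ are holomorphic at $p$, and
\begin{equation}\label{eq:poles}
v_1^2=\frac{\kappa^2}{4(w-p)}+O(|w-p|^{-1/2}),\qquad
u_2^2=-\frac{\kappa^2}{4(w-p)}+O(|w-p|^{-1/2}).
\end{equation}
The measures have bounded density near $q$. So $u_j$ and $v_j$ are $O(|w-q|^{-1})$ on all contours near $q$ that we use below.

Put $\psi(w)=(q-w)^2$. Let $\gamma$ be the upper semicircle with diameter $[p,q]$, oriented from $q$ to $p$. Let $\gamma_\epsilon$ be the part of $\gamma$ at distance at least $\epsilon$ from $p$ and $q$, and define
\[
J(\phi)=\lim_{\epsilon\to0}\ \im\int_{\gamma_\epsilon}\psi\,\phi\,dw .
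\]
By Cauchy's theorem and our hypothesis, $J(f_1'^2+f_2'^2)=0$. We evaluate the terms of $\sum_j(v_j^2+u_j^2+2u_jv_j)$ separately.

For $v_j^2$, close $\gamma_\epsilon$ along the diameter, using two arcs of radius $\epsilon$. The real segment contributes nothing to the imaginary part, and the arc at $q$ contributes $O(\epsilon)$. On the arc at $p$ the argument of $w-p$ decreases from about $\pi/2$ to $0$. By \eqref{eq:poles},
\[
J(v_1^2)=\frac\pi8\kappa^2\psi(p),\qquad J(v_2^2)=0 .
\]

For $u_j^2$, close $\gamma_\epsilon$ along $\R\setminus[p,q]$ instead. This is allowed since $\psi u_j^2=O(w^{-2})$. Now the argument of $w-p$ increases from about $\pi/2$ to $\pi$, and we get
\[
J(u_1^2)=0,\qquad J(u_2^2)=\frac\pi8\kappa^2\psi(p).
\]

For the mixed terms, Cauchy's formula on the full circle gives
\[
\im\int_\gamma\frac{\psi(w)v_j(w)}{(w-t)^2}\,dw=\pi\,(\psi v_j)'(t),\qquad p<t<q .
\]
The integral of the absolute value is $O(|\log(q-t)|)$ as $t\to q$. For $j=2$ it is $O(1/(t-p))$ as $t\to p$, where $\mu_2$ has density $O(\sqrt{t-p})$. The measure $\mu_1$ has no mass just to the right of $p$. So Fubini's theorem applies, and $J(u_jv_j)=\int_{(p,q)}(\psi v_j)'\,d\mu_j$.

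Adding up,
\[
\frac\pi8\kappa^2\psi(p)=-\sum_{j=1}^2\int_{(p,q)}(\psi v_j)'\,d\mu_j .
\]
This is \eqref{eq:identity}, because
\[
-\frac{\partial}{\partial t}\,\frac{(q-t)^2}{(s-t)^2}=\frac{2(q-t)(s-q)}{(s-t)^3}.
\qedhere
\]
\end{proof}

For example, $f_1=\sqrt w$, $f_2=i\sqrt w$, $p=0$ and $q=1$ give
\begin{equation}\label{eq:model}
\int_0^1\!\!\int_1^\infty\frac{(1-t)(s-1)}{(s-t)^3}\sqrt{st}\;ds\,dt=\frac{\pi^2}{16}.
\end{equation}

\begin{corollary}\label{cor:end}
Suppose that the hypotheses of Proposition \ref{prop:identity} hold for all large $q$, and that $X_j(t)/\sqrt t\to a$ as $t\to+\infty$ for one index $j$. Then $\kappa\ge a$.
\end{corollary}

\begin{proof}
In \eqref{eq:identity} keep only this index and the range $s>q$. Rescale $s$ and $t$ by $q$, let $q\to\infty$, and use Fatou's lemma and \eqref{eq:model}.
\end{proof}

\section{Strips with planar ends}

We now describe the Weierstrass data to which the identity will be applied. The map $z=\log w$ takes $\Hh$ to the strip $0<\im z<\pi$, and the height differential will be $dh=dz=dw/w$. It is convenient to keep $w$ as the coordinate.

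Let $V\subset\R\cup\{\infty\}$ be a finite set of {\em vertices}. It consists of $0$ and $\infty$, a set $B$ of $r-2$ {\em planar points}, and $N$ further points, the {\em corners}. The components of $\R\setminus V$ are the {\em arcs}.

\begin{definition}\label{df:admissible}
A function $G$ on $\Hh$ is {\em admissible} if $G=P\sqrt S$, where
\begin{enumerate}
\item $S$ is a rational function mapping $\Hh$ to $\Hh$ whose set of zeros and poles is $V$;
\item $P(w)=\lambda\,w^{\pm1}\prod_{b\in B}(w-b)^{\pm2}$ with $\lambda>0$ and independent signs;
\item $G$ has order $\pm3/2$ at the planar points and order $\pm1/2$ at $0$ and $\infty$.
\end{enumerate}
\end{definition}

The zeros and poles of $S$ are simple and alternate along $\R\cup\{\infty\}$. So $G$ is a Schwarz--Christoffel integrand, with exponents $\pm1/2$ at the corners. We call a corner a {\em zero} or a {\em pole} according to the behavior of $S$.

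Up to a rotation about the vertical axis, the minimal surface with Weierstrass data $G$ and $dh$ is given by $X_1=\im f_1$, $X_2=\im f_2$ and $X_3=\log|w|$, where
\begin{equation}\label{eq:weier}
f_1'=\frac{G+G^{-1}}{2w},\qquad f_2'=\frac{G-G^{-1}}{2iw},\qquad f_1'^2+f_2'^2=\frac1{w^2}.
\end{equation}
On the real axis, $P$ has the sign of $w$. Therefore:
\begin{itemize}
\item On an arc with $S>0$, $f_1'$ is positive and $f_2'$ is imaginary. So $X_1$ is constant and $X_2$ has zero normal derivative.
\item On an arc with $S<0$, the same holds with the indices exchanged.
\end{itemize}
Every arc is thus a symmetry curve in a vertical plane.

We say that $G$ {\em solves the period problem} if the constants of integration can be chosen so that $X_1=0$ on all arcs with $S>0$ and $X_2=0$ on all arcs with $S<0$. This holds whenever the Weierstrass representation is single valued on the hyperelliptic curve that carries $G$. Indeed, the arcs of each kind are fixed by one antiholomorphic involution of that curve, and this involution then acts as the reflection in a single plane.

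Reflecting in the two planes gives a surface with $r$ ends. It consists of four disks with $r+N$ vertices each, so its genus $g$ satisfies
\begin{equation}\label{eq:genus}
2g+2=r+N .
\end{equation}

Three substitutions preserve both admissibility and the period condition. We can multiply $w$ by a positive constant. We can replace $G$ by $i/G$, which exchanges $X_1$ with $X_2$ and zeros with poles. And we can replace $G(w)$ by $-i\,\overline{G(-\bar w)}$, which exchanges the two edges of the strip.

\begin{proposition}\label{prop:positive}
If $G$ is admissible and solves the period problem, then $X_1\ge0$ and $X_2\ge0$ on $\Hh$.
\end{proposition}

\begin{proof}
It suffices to treat $X_1$. We first show that it is bounded from below. It is bounded near the corners, where $f_1'$ has order $-1/2$.

Let $b$ be a planar point or $0$. Then $f_1'$ is $(w-b)^{-3/2}$ times a function that is holomorphic and non-zero at $b$. On one of the two arcs at $b$ we have $f_1'>0$. If this is the right arc, then
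\[
f_1=-c\,(w-b)^{-1/2}+O(1),\qquad c>0,
\]
and the leading term has non-negative imaginary part on $\Hh$. The case of the left arc is the mirror image of this one. The vertex $\infty$ is treated in the same way in the coordinate $-1/w$.

So $\max(-X_1,0)$ is bounded. Extend it to the lower half plane by even reflection. The extension is subharmonic across the arcs with $S<0$, where $X_1$ has zero normal derivative. It is also subharmonic across the arcs with $S>0$, where it vanishes. A bounded subharmonic function on the sphere minus $V$ is constant, and here the constant is $0$.
\end{proof}

Let $p>0$ be a corner. We define its {\em size} by
\begin{equation}\label{eq:size}
\sigma(p)=\frac{|\res_pG^{\pm2}|}{p}=\frac{P(p)^{\pm2}\,|\res_pS^{\pm1}|}{p},
\end{equation}
with the upper sign at a pole and the lower sign at a zero. The size does not change when $w$ is rescaled.

\begin{proposition}\label{prop:corner}
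If $G$ is admissible and solves the period problem, then $(X_1,X_2)$ has a corner of strength $\kappa=\sqrt{\sigma(p)/p}$ at every corner $p>0$. The identity \eqref{eq:identity} holds for every $q>p$ that is not a vertex.
\end{proposition}

\begin{proof}
We may assume that $p$ is a zero. Then $G=(w-p)^{1/2}E(w)$, with $E$ holomorphic and positive on the real axis near $p$. Inserting this in \eqref{eq:weier} gives the form required in Definition \ref{df:corner}, with $\kappa=1/(pE(p))$. By the period condition both $X_j$ vanish at $p$. The remaining hypotheses of Proposition \ref{prop:identity} follow from Proposition \ref{prop:positive} and $f_1'^2+f_2'^2=w^{-2}$.
\end{proof}

Observe that $(p,q)$ may contain other corners and planar points.

\section{The basic examples}

We first try out the identity on surfaces with few ends. The two propositions in this section are not needed for the general bound. On the last positive arc, one of the $X_j$ is asymptotic to $a\sqrt t$, where
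\[
a^2=\lim_{t\to\infty}\frac{\max(|G(t)|^{2},|G(t)|^{-2})}{t}.
\]
By Corollary \ref{cor:end}, every positive corner satisfies $\kappa\ge a$.

With two ends we recover a special case of Schoen's theorem (\cite{sch}).

\begin{proposition}
If $r=2$ and the admissible function $G$ solves the period problem, then there are no corners.
\end{proposition}

\begin{proof}
We may assume $P=\lambda w$. Then $S$ has a pole at $0$ and a zero at $\infty$. All residues of $S$ have the same sign, so
\[
a^2=\lambda^2\sum_v|\res_vS|,
\]
where the sum runs over the poles of $S$. A pole $p>0$ has $\kappa^2=\lambda^2|\res_pS|$. This is less than $a^2$, since $0$ contributes to the sum as well. So there is no positive pole, and by symmetry no negative one. Hence $S$ has degree one.
\end{proof}

The next examples have all corners on one edge of the strip and all planar points on the other. For $m,n\ge0$, $0<p_1<\dots<p_{2n+1}$ and $0<b_1<\dots<b_{2m+1}$, let
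\begin{equation}\label{eq:dh}
G^2=\lambda^2\,w\prod_{i=1}^{2n+1}(w-p_i)^{(-1)^{i+1}}\prod_{j=1}^{2m+1}(w+b_j)^{3(-1)^j},
\qquad dh=\frac{dw}{w}.
\end{equation}
These data are admissible, with $r=2m+3$ and $g=m+n+1$. The orders of the two factors are listed in the table.

\begin{center}
\begin{tabular}{c|cccc}
Vertex & $-b_j$ & $0$ & $p_i$ & $\infty$\\ \hline
$S$ & $(-1)^{j+1}$ & $-1$ & $(-1)^{i+1}$ & $-1$\\
$P$ & $2(-1)^j$ & $1$ & $0$ & $1$
\end{tabular}
\end{center}

The case $m=n=0$ contains Costa's surface, with $p_1=b_1$ and $\kappa^2=8a^2$. The case $m=0$, $n=1$ contains the Horgan surface, which does not exist (\cite{web}). For $m=0$ the identity gives an explicit bound at once.

\begin{proposition}
If $m=0$ and the data \eqref{eq:dh} solve the period problem, then $n\le7$.
\end{proposition}

\begin{proof}
Normalize $b_1=1$, so that $a^2=\lambda^{-2}$. Write
\[
\prod_{i=1}^{2n+1}(w-p_i)^{(-1)^i}=\sum_{i\text{ odd}}\frac{\alpha_i}{w-p_i},
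\qquad \alpha_i>0,\quad \sum\alpha_i=1 .
\]
For odd $i$ the strength at $p_i$ satisfies $\kappa^2=\lambda^{-2}\alpha_i(1+p_i)^3/p_i^3$. So $\kappa\ge a$ implies
\[
\sum_{i\text{ odd}}\frac{p_i^3}{(1+p_i)^3}\le1 .
\]
Turning the surface upside down by $w\mapsto1/\bar w$ gives the same inequality for the points $1/p_i$. Add the two inequalities and use $1+p^3\ge(1+p)^3/4$. The result is $n+1\le8$.
\end{proof}

\section{The general case}

We will now bound the number of corners for any number of ends, with no assumption on how the vertices are distributed over the two edges. In this section $G$ is admissible and solves the period problem. The letters $c$ and $C$ denote positive constants that depend only on $r$.

We measure the Gauss map on the center line of the strip:
\[
U(\xi)=\log|G(ie^\xi)|,\qquad \xi\in\R .
\]
Fix $L\ge1$ with $2(r-2)e^{-2L}\le1/4$. Let $\Omega$ be the set of $\xi$ that have distance more than $L$ from all the points $\log|b|$, $b\in B$. It has at most $r-1$ components. By the formula for $P$,
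\begin{equation}\label{eq:Pcompare}
c\le\frac{P(e^t)}{|P(ie^\xi)|}\le C\qquad\text{for } t\in\Omega,\ |t-\xi|\le1 .
\end{equation}

\begin{proposition}\label{prop:growth}
On $\Omega$ we have $|U'|\ge1/4$. Consequently, for $M>0$ the set
\[
K_M=(\R\setminus\Omega)\cup\{\xi\in\Omega:|U(\xi)|\le M\}
\]
is a union of at most $2r$ intervals, of total length at most $2Lr+8Mr$.
\end{proposition}

\begin{proof}
On $\Omega$, the derivative of $\log|ie^\xi-b|$ is within $e^{-2L}$ of $0$ or of $1$. So the derivative of $\log|P(ie^\xi)|$ is within $1/4$ of an odd integer. By the Schwarz--Pick lemma, $|S'(w)|\le\im S(w)/\im w$. So the derivative of $\frac12\log|S(ie^\xi)|$ is at most $1/2$ in absolute value.

This proves the first claim. It follows that $U$ is monotone on each component of $\Omega$, and that $|U|\le M$ holds there on an interval of length at most $8M$.
\end{proof}

Where $|U|$ is large, the boundary of the surface moves away from the vertical axis. The identity transports this information to all corners.

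\begin{proposition}\label{prop:size}
Every corner $p>0$ has size $\sigma(p)\ge c$.
\end{proposition}

\begin{proof}
The harmonic function $\re(e^{-i\pi/4}\sqrt S)$ is positive on $\Hh$ and equals $|S|^{1/2}/\sqrt2$ on the arcs. Its value at $ie^\xi$ is at least the Poisson integral of these boundary values. The same is true with $-1/S$ in place of $S$. Together with \eqref{eq:Pcompare} this gives
\[
\int_\xi^{\xi+1}|G(e^t)|^{\pm1}\,dt\le Ce^{\pm U(\xi)}\qquad\text{if }[\xi,\xi+1]\subset\Omega .
\]
By the Cauchy--Schwarz inequality the product of the two integrals is at least $1$. So one of them is at most $Ce^{-|U(\xi)|}$, and the other is at least $ce^{|U(\xi)|}$.

Let $D(t)=X_1(e^t)-X_2(e^t)$. This function is continuous across the corners. By \eqref{eq:weier}, on positive arcs of both kinds,
\[
D'(t)=\tfrac12\left(|G(e^t)|-|G(e^t)|^{-1}\right).
\]
Hence we can fix $M$, depending only on $r$, so that $|D(\xi+1)-D(\xi)|\ge4$ whenever $[\xi,\xi+1]$ misses $K_M$. Since $|D|\le X_1+X_2$, we obtain
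\begin{equation}\label{eq:large}
\int_I(X_1+X_2)(e^t)\,dt\ge4
\end{equation}
for every interval $I$ of length $2$ that misses $K_M$.

Now rescale $w$ so that $p=1$. By Proposition \ref{prop:growth} there is $\xi\in[1,C]$ such that $[\xi,\xi+8]$ misses $K_M$. Apply \eqref{eq:large} to the three intervals $[\xi,\xi+2]$, $[\xi+3,\xi+5]$ and $[\xi+6,\xi+8]$. For two of them, say $I$ to the left of $I'$, and for one index $j$,
\[
\int_IX_j(e^t)\,dt\ge2,\qquad\int_{I'}X_j(e^t)\,dt\ge2 .
\]
Choose $q\notin V$ such that $\log q$ lies between $I$ and $I'$, at distance at least $1/4$ from both.

All terms in \eqref{eq:identity} are non-negative. We keep only the index $j$ and the ranges $\log t\in I$, $\log s\in I'$. There the kernel $(q-t)(s-q)/(s-t)^3$ is at least $c$. Also $q\le C$. Thus $\sigma(p)=\kappa^2\ge c$.
\end{proof}

\begin{theorem}\label{thm:count}
For each $r$ there is a constant $C(r)$ with the following property. If an admissible function $G$ with $r-2$ planar points solves the period problem, then it has at most $C(r)$ corners.
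\end{theorem}

\begin{proof}
By symmetry it suffices to count the positive corners. We will use the partial fraction expansion
\[
S(w)=\alpha+\beta w+\sum_v\frac{|\res_vS|}{v-w},\qquad\alpha\in\R,\ \beta\ge0,
\]
and the analogous expansion of $-1/S$.

First we consider the corners outside $K_M$. For a pole $p>0$ the expansion gives $\im S(ip)\ge|\res_pS|/(2p)$. If $\log p\in\Omega$, then \eqref{eq:size} and \eqref{eq:Pcompare} yield
\[
\sigma(p)\le2P(p)^2|S(ip)|\le Ce^{2U(\log p)} .
\]
Likewise $\sigma(p)\le Ce^{-2U(\log p)}$ for a zero. By Proposition \ref{prop:size}, we can fix $M$, depending only on $r$, with the following property. In $\Omega$ there is no pole where $U<-M$, and no zero where $U>M$.

On each component of $\R\setminus K_M$ the sign of $U$ is constant, and there is no planar point. So the corners there alternate between zeros and poles, while only one of the two kinds is allowed. Each component therefore contains at most one corner, and there are at most $2r+1$ components.

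Now we consider the corners in $K_M$. Cut the intervals of $K_M$ at the logarithms of the positive planar points and of the positive critical points of $P$. This leaves at most $4r$ intervals, on each of which $P(e^t)$ is positive and monotone.

Take three consecutive corners in one of these intervals. They alternate between zeros and poles. By monotonicity, two adjacent ones among them form a pole $p$ and a zero $p'$ with $P(p)\le P(p')$. Differentiating the expansion of $S$ at $p'$ gives
\[
\frac1{|\res_{p'}S^{-1}|}=S'(p')\ge\frac{|\res_pS|}{(p-p')^2}.
\]
With \eqref{eq:size} and Proposition \ref{prop:size} we conclude
\[
c\le\sigma(p)\,\sigma(p')\le\frac{P(p)^2}{P(p')^2}\cdot\frac{(p-p')^2}{pp'}
\le4\sinh^2\frac{\log p-\log p'}{2}.
\]
So any three consecutive corners in such an interval span a length of at least $c$ in the coordinate $\log w$. The total length of $K_M$ is at most $C$, so $K_M$ contains at most $C$ corners.
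\end{proof}

Since the data \eqref{eq:dh} are admissible, we obtain:

\begin{corollary}\label{cor:period}
For each $m\ge0$ there is $n_0(m)$ such that for $n>n_0(m)$ no choice of $\lambda$, $p_i$ and $b_j$ solves the period problem for the data \eqref{eq:dh}.
\end{corollary}

\section{Embeddedness}

It remains to see that embedded surfaces have admissible Gauss maps.

\begin{theorem}\label{thm:embedded}
Let $\Sigma$ be an embedded minimal surface with $r$ horizontal ends, whose middle ends are planar. Suppose that $\Sigma$ is symmetric with respect to the vertical planes $X_1=0$ and $X_2=0$, and that $Q=\Sigma\cap\{X_1>0,\ X_2>0\}$ is a disk. Then the genus of $\Sigma$ is at most $(r+C(r)-2)/2$.
\end{theorem}

\begin{proof}
Since $\Sigma$ is embedded and not flat, it meets both planes orthogonally. In particular its tangent plane is horizontal at all points on the vertical axis. Each end is a graph and meets $Q$ in one sector.

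So the closure of $Q$ in the compactified surface is a closed disk. Its boundary consists of arcs lying alternately in the two planes. They meet at right angles, either at an end or at a point of $\Sigma$ on the axis. Map $Q$ conformally to $\Hh$, sending the bottom end to $0$ and the top end to $\infty$. Let $B$ be the set of images of the middle ends, and let the corners be the images of the points on the axis.

The function $X_3$ has zero normal derivative on the arcs. It is bounded near the corners and planar points, and has logarithmic singularities at $0$ and $\infty$. By reflection, $X_3=\log|w|$ after a dilation and a vertical translation.

Write $X_j=\im f_j$ for $j=1,2$. Conformality means $f_1'^2+f_2'^2=w^{-2}$. So $G=w(f_1'+if_2')$ has neither zeros nor poles in $\Hh$, and \eqref{eq:weier} holds. The function $G$ is the Gauss map, up to a rotation of the sphere.

On an arc in the plane $X_1=0$ we have $f_1'>0$, because $X_1>0$ in $Q$, and $f_2'$ is imaginary. By \eqref{eq:weier}, $G/w$ is positive there. In the same way, $G/(iw)$ is positive on the arcs in the plane $X_2=0$. Let $S$ be a rational function mapping $\Hh$ to $\Hh$ which is positive on the arcs of the first kind and negative on those of the second. Then $P=G/\sqrt S$ is real on all arcs and has the sign of $w$.

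At a finite vertex $v$, a local coordinate of the compactified surface is $(w-v)^{1/2}$. In this coordinate $X_1+iX_2$ is a local diffeomorphism at a corner, and it has a simple pole at an end. Hence $G$ has order $\pm1/2$ at the corners, $\pm3/2$ at the planar points, and $\pm1/2$ at $0$. The same argument gives order $\pm1/2$ at $\infty$.

It follows that $P$ is rational, with zeros and poles only at vertices. It changes sign at $0$ and at no other finite vertex. So its order is odd at $0$ and even at the corners and planar points. Since $\sqrt S$ has order $\pm1/2$ at each vertex, the order of $P$ is $\pm1$ at $0$, $0$ at the corners, and $\pm2$ at the planar points.

Thus $G$ is admissible, and it solves the period problem by construction. The claim follows from Theorem \ref{thm:count} and \eqref{eq:genus}.
\end{proof}

\begin{corollary}\label{cor:ww}
For each $m\ge1$, an embedded minimal surface of type $\DHs_{m,n}$ can exist for only finitely many $n$. In particular, the embeddedness conjecture of \cite{ww} is false.
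\end{corollary}

\begin{proof}
Such a surface has two catenoidal ends and $2m+1$ planar ends. The fixed curves of its two vertical reflections cut it into four disks. If it is embedded, these disks are its intersections with the four quadrants, so Theorem \ref{thm:embedded} applies with $r=2m+3$. But its genus is $m+n+1$.
\end{proof}

\begin{remark}\label{rem:ww}
Corollary \ref{cor:ww} uses only the ends, the genus and the symmetries of $\DHs_{m,n}$. Corollary \ref{cor:period} is stronger, since it does not assume embeddedness, but it refers to the specific data \eqref{eq:dh}. For these data it shows that \cite[Theorem B(i)]{ww} requires an upper bound on $n$ in terms of $m$. Some restriction of this kind was already visible for $m=0$, a case which that theorem leaves out. We have not identified the step in \cite{ww} that fails for large $n$.
\end{remark}

\begin{remark}
The assumption that $Q$ is a disk cannot be dropped. The surfaces of \cite{hm} with a planar middle end and odd genus have two orthogonal vertical symmetry planes, three ends, and arbitrarily large genus.

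We have not determined the best value of $C(r)$. Our argument excludes no particular pair $(m,n)$ with $m\ge1$ until the constants are computed, and we make no claim about the case $n=m$. It does not disprove the Hoffman--Meeks conjecture either. It shows that for each $r$, all but finitely many genera must be realized by surfaces outside the class considered here.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bi}
Y.~Bi.
\newblock Minimal surfaces with density two at infinity.
\newblock arXiv:2611.08212, 2026.

\bibitem{cos}
C.~Costa.
\newblock Example of a complete minimal immersion in $\R^3$ of genus one and three embedded ends.
\newblock {\em Bol. Soc. Brasil. Mat.}, 15:47--54, 1984.

\bibitem{don}
W.~F. Donoghue.
\newblock {\em Monotone Matrix Functions and Analytic Continuation}.
\newblock Springer, 1974.

\bibitem{fw}
S.~Fujimori and M.~Weber.
\newblock Triply periodic minimal surfaces bounded by vertical symmetry planes.
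\newblock {\em Manuscripta Math.}, 129:29--53, 2009. arXiv:0805.3095.

\bibitem{hk}
D.~Hoffman and H.~Karcher.
\newblock Complete embedded minimal surfaces of finite total curvature.
\newblock In {\em Geometry V}, Encyclopaedia Math. Sci. 90, pages 5--93. Springer, 1997.

\bibitem{hm}
D.~Hoffman and W.~H. Meeks~III.
\newblock Embedded minimal surfaces of finite topology.
\newblock {\em Ann. of Math.}, 131:1--34, 1990.

\bibitem{kap}
N.~Kapouleas.
\newblock Complete embedded minimal surfaces of finite total curvature.
\newblock {\em J. Differential Geom.}, 47:95--169, 1997.

\bibitem{lr}
F.~J. L\'opez and A.~Ros.
\newblock On embedded complete minimal surfaces of genus zero.
\newblock {\em J. Differential Geom.}, 33:293--300, 1991.

\bibitem{mp}
W.~H. Meeks~III and J.~P\'erez.
\newblock The classical theory of minimal surfaces.
\newblock {\em Bull. Amer. Math. Soc.}, 48:325--407, 2011.

\bibitem{mw}
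W.~H. Meeks~III and M.~Wolf.
\newblock Minimal surfaces with the area growth of two planes: the case of infinite symmetry.
\newblock {\em J. Amer. Math. Soc.}, 20:441--465, 2007.

\bibitem{rice}
J.~R. Rice.
\newblock A path independent integral and the approximate analysis of strain concentration by notches and cracks.
\newblock {\em J. Appl. Mech.}, 35:379--386, 1968.

\bibitem{rs}
X.~Ros-Oton and J.~Serra.
\newblock The Pohozaev identity for the fractional Laplacian.
\newblock {\em Arch. Ration. Mech. Anal.}, 213:587--628, 2014.

\bibitem{sch}
R.~Schoen.
\newblock Uniqueness, symmetry, and embeddedness of minimal surfaces.
\newblock {\em J. Differential Geom.}, 18:791--809, 1983.

\bibitem{tr}
M.~Traizet.
\newblock An embedded minimal surface with no symmetries.
\newblock {\em J. Differential Geom.}, 60:103--153, 2002.

\bibitem{web}
M.~Weber.
\newblock On the Horgan minimal non-surface.
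\newblock {\em Calc. Var. Partial Differential Equations}, 7:373--379, 1998.

\bibitem{ww}
M.~Weber and M.~Wolf.
\newblock Teichm\"uller theory and handle addition for minimal surfaces.
\newblock {\em Ann. of Math.}, 156:713--795, 2002.

\bibitem{woh}
M.~Wohlgemuth.
\newblock Minimal surfaces of higher genus with finite total curvature.
\newblock {\em Arch. Rational Mech. Anal.}, 137:1--25, 1997.

\end{thebibliography}
\end{document}
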